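\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=0.35in}

\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\des}{des}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{nonumthm}{Theorem}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}

\title{A Banach space isomorphic to all of its block subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a reflexive Banach space with a subsymmetric basis, containing no copy of $c_0$ or $\ell^p$, in which all block subspaces are uniformly isomorphic and every normalized block sequence has a subsequence equivalent to the basis. This gives negative solutions to the block version of the homogeneous space problem, to Rosenthal's problem on characterizing the standard bases of $c_0$ and $\ell^p$, and to Argyros' problem on spaces with a unique spreading model.
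\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

A recurring theme in Banach space theory is that a sufficiently homogeneous space must be a classical one. The best known application of the Ramsey theory of block sequences is a result of this kind, the solution of the homogeneous space problem:

\begin{nonumthm}[Gowers \cite{G}, Komorowski--Tomczak-Jaegermann \cite{KT}]
An infinite-dimensional Banach space which is isomorphic to all of its infinite-dimensional closed subspaces is isomorphic to $\ell^2$.
\end{nonumthm}

Its counterpart for bases is much older:

\begin{nonumthm}[Zippin \cite{Z}]
A normalized basis which is equivalent to all of its normalized block sequences is equivalent to the standard basis of $c_0$ or of $\ell^p$ for some $1\leq p<\infty$.
\end{nonumthm}

Gowers' dichotomy, its exact form due to Rosendal \cite{R}, and its local form due to Smythe \cite{Sm} all proceed by passing to block subspaces, and the analytical example of a Ramsey family given in \S8 of \cite{Sm} rests on the homogeneity of $c_0$ and $\ell^p$. One would like to know whether there are other spaces in which nothing can be gained by passing to a block subspace. The first way to make this precise is to replace equivalence by isomorphism in Zippin's theorem.

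\begin{problem}[The block homogeneous problem, see \cite{FR2}]
If a Banach space with a basis is isomorphic to all of its block subspaces, must it be isomorphic to $c_0$ or some $\ell^p$?
\end{problem}

This arose in the work of Ferenczi and Rosendal on the complexity of isomorphism \cite{FR1}. It has been conjectured, more strongly, that any other space with an unconditional basis has continuum many non-isomorphic block subspaces, and even that $E_0$ reduces to isomorphism between them; see \cite{FG} and \cite{FR2}.

The second way is to keep equivalence, but to allow the passage to a subsequence. A normalized basis is called a \emph{Rosenthal basis} if each of its normalized block sequences has a subsequence equivalent to it.

\begin{problem}[Rosenthal, see \cite{FPR}]
Is every Rosenthal basis equivalent to the standard basis of $c_0$ or some $\ell^p$?
\end{problem}

The answer is known to be positive under several additional hypotheses:

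\begin{nonumthm}[Ferenczi--Pelczar--Rosendal \cite{FPR}]
A Rosenthal basis is equivalent to the standard basis of $c_0$ or some $\ell^p$ if the constants of equivalence can be bounded uniformly, or if the subsequence can be selected continuously, or if the biorthogonal functionals also form a Rosenthal basis.
\end{nonumthm}

Rosenthal's problem has an asymptotic version, in which the hypothesis is weaker still.

\begin{problem}[Argyros, see \cite{AOST}]
If all spreading models of normalized basic sequences in a Banach space are equivalent, must they be equivalent to the standard basis of $c_0$ or some $\ell^p$?
\end{problem}

Here too the answer is positive when the equivalence is uniform, see \cite{AOST}. Argyros and Motakis \cite{AM2} showed, with a space whose only spreading model is $\ell^1$, that uniformity cannot always be obtained by passing to a subspace. The closest earlier example for the first two problems is Schlumprecht's space \cite{Sc}, in which every block sequence has a further \emph{block sequence} that is equivalent to the basis and has complemented span \cite{AS}. That space has an $\ell^1$ spreading model \cite{KL}, so its basis is not a Rosenthal basis.

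To our knowledge, all three problems have remained open. We answer them negatively with a single example. In \S\ref{sec:2} we define a Banach space $\X$ with a normalized $1$-subsymmetric basis $(e_n)$, together with a family of auxiliary norms indexed by the subsets of $\N$. In \S\ref{sec:3} we show that a block sequence is determined, up to equivalence, by the auxiliary norms of its individual terms. This is combined with a compactness argument in \S\ref{sec:4} to solve the problems of Rosenthal and Argyros:

\begin{thm}\label{thm:Rosenthal}
The space $\X$ is reflexive and contains no copy of $c_0$ or $\ell^p$, $1\leq p<\infty$. Every normalized block sequence in $\X$ has a subsequence which is equivalent to $(e_n)$ and spans a complemented subspace.
\end{thm}

\begin{cor}\label{cor:spreading}
Every normalized basic sequence in $\X$ has a subsequence which is equivalent to $(e_n)$ and spans a complemented subspace. In particular, the spreading models of such sequences are all equivalent, and none is equivalent to the standard basis of $c_0$ or $\ell^p$.
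\end{cor}

In \S\ref{sec:5} we solve the block homogeneous problem. In contrast with Rosenthal's problem, a uniformity hypothesis does not change the answer.

\begin{thm}\label{thm:homogeneous}
There is a constant $K$ such that every block subspace of $\X$ is $K$-isomorphic to $\X$.
\end{thm}

Convexifying $\X$ yields a whole scale of such spaces:

\begin{cor}\label{cor:continuum}
There are continuum many pairwise totally incomparable Banach spaces with all of the above properties.
\end{cor}

Some remaining problems are collected in \S\ref{sec:last}.

The construction draws on several earlier ideas. The norm is defined recursively in the manner of Figiel--Johnson \cite{FJ} and Schlumprecht \cite{Sc}, and the tree argument in \S\ref{sec:3} is a relative of the ``basic inequality'' for mixed Tsirelson spaces, see \cite{AT}. Restricting which functionals may be combined according to their weights is the method of saturation under constraints, introduced by Odell and Schlumprecht \cite{OS1} \cite{OS2} and developed by Argyros and Motakis \cite{AM1} \cite{AM2}. Reserving a scale for each member of a countable dense set is how the universal spaces of Pe{\l}czy\'nski \cite{P2} and Lindenstrauss--Tzafriri (\S4.b in \cite{LT1}) are built. What is new is the particular constraint, which survives the substitution of block sequences for the basis at a bounded cost, and a device by which the norm imitates each of its own vectors at a later scale.

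Beyond the standard facts about basic sequences in the first three chapters of \cite{AK}, no background is needed. None of the results quoted above is used in the proofs.

\section{A family of norms}\label{sec:2}

Scalars may be real or complex. We take $\N=\{1,2,\ldots\}$, and intervals such as $[1,q)$ and $(M,\infty)$ are intervals in $\N$. Let $c_{00}$ be the space of finitely supported scalar sequences, with unit vectors $(e_n)$ and coordinate functionals $(e_n^*)$. For $x\in c_{00}$ and $E\subseteq\N$, we write $Ex$ for the restriction of $x$ to $E$ and $|x|$ for its coordinatewise modulus. For finite $E$, let $\one_E=\sum_{n\in E}e_n$.

Sets $E_1,E_2,\ldots\subseteq\N$ are \emph{successive} if, whenever $i<i'$, each element of $E_i$ is less than each element of $E_{i'}$. Empty sets are allowed. Vectors or functionals are successive if their supports are. A \emph{block sequence} is an infinite sequence $(x_k)$ of successive non-zero vectors in $c_{00}$, and its closed span $[x_k]$ is a \emph{block subspace}. A \emph{spread} of $\sum a_ne_n$ is a vector $\sum a_ne_{\sigma(n)}$ with $\sigma$ strictly increasing. A norm on $c_{00}$ is \emph{$1$-subsymmetric} if it is invariant under spreads and $|x|\leq|y|$ implies $\|x\|\leq\|y\|$.

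Our constraint is expressed by the following quantity.

\begin{defn}
The \emph{descent} $\des(A_1,\ldots,A_d)$ of a finite sequence of subsets of $\N$ is the largest $m\geq0$ for which there are $i_1<\cdots<i_m$ and $r_l\in A_{i_l}$ with $r_1\geq r_2\geq\cdots\geq r_m$.
\end{defn}

Thus, the sets are successive exactly when their descent is at most $1$.

\begin{lemma}\label{lem:descent}
\begin{enumerate}
\item Descent does not increase when terms are deleted or replaced by subsets. If each term is replaced by at most three consecutive copies of itself, the descent is at most tripled.
\item $\des(A_1\cup B_1,\ldots,A_d\cup B_d)\leq\des(A_1,\ldots,A_d)+\des(B_1,\ldots,B_d)$.
\item If $\des(A_1,\ldots,A_d)\leq m$, then any given number belongs to at most $m$ of the $A_i$, and at most $m$ of the $A_i$ are infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A_{i_1},\ldots,A_{i_{m+1}}$ are infinite, one can choose $r_{m+1}\leq r_m\leq\cdots\leq r_1$, in this order, with $r_l\in A_{i_l}$. The rest is immediate from the definition.
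\end{proof}

We now fix the parameters. For $q\in\N$, put
\[
J_q=6^q,\qquad \Gamma_q=2^{3^q},\qquad G_q=\prod_{r<q}\Gamma_r,\qquad
\gamma_{q,j}=2^{-j2^{-q}}\Gamma_q\quad(0\leq j\leq J_q).
\]
Then $\gamma_{q,j}$ decreases from $\Gamma_q$ to $1$ as $j$ runs from $0$ to $J_q$, and $\Gamma_q\geq2G_q^2$. Starting from $N_0=1$, define integers recursively by
\[
n_{q,J_q}=2^q4^{J_q}\Gamma_qN_{q-1},\qquad n_{q,j}=2n_{q,j+1}^2\quad(0\leq j<J_q),\qquad N_q=n_{q,0}.
\]
The sequence $(N_q)$ is increasing, and for all $0\leq j\leq J_q$,
\begin{equation}\label{eq:small}
\frac{4^{J_q}\Gamma_q}{n_{q,j}}\leq\frac{2^{-q}}{N_{q-1}}.
\end{equation}
Lastly, let $(u_q)_{q\in\N}$ list the non-zero vectors in $c_{00}$ with non-negative rational coordinates, so that each appears infinitely often and $u_q$ has at most $N_{q-1}$ non-zero coordinates.

\begin{defn}
Let $A\subseteq\N$, $q\in A$, and $0\leq j\leq J_q$. A sequence $(A_1,\ldots,A_d)$ is \emph{$(q,j)$-admissible in $A$} if each $A_i\subseteq A\cap(q,\infty)$ and $\des(A_1,\ldots,A_d)\leq4^j$.
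\end{defn}

\begin{defn}
For finite $A\subseteq\N$ and $x\in c_{00}$, let
\begin{equation}\label{eq:norm}
\|x\|_A=\max\Big\{\|x\|_{\ell^\infty},\ \max\ \pi_q(A)\frac{\gamma_{q,j}}{n_{q,j}}\sum_{i=1}^d\|E_ix\|_{A_i}\Big\}.
\end{equation}
The inner maximum is over all $q\in A$, $0\leq j<J_q$, $d\leq n_{q,j}$, successive sets $E_1,\ldots,E_d$, and sequences $(A_1,\ldots,A_d)$ which are $(q,j)$-admissible in $A$. The factor $\pi_q(A)$ is
\begin{equation}\label{eq:pi}
\pi_q(A)=\min\Big\{1,\ \frac{2\|u_q\|_{A\cap[1,q)}}{\|u_q\|_{[1,q)}}\Big\}.
\end{equation}
We call the expressions in the inner maximum the \emph{terms} of $\|x\|_A$, and $q$ the \emph{label} of the term.
\end{defn}

This is a recursion on $\sum_{a\in A}2^a$: when $q\in A$, this number is smaller for each of $A_i$, $A\cap[1,q)$, and $[1,q)$ than it is for $A$. By \emph{induction on $A$} we will mean induction on this number. Note that $\|\cdot\|_\emptyset$ is the supremum norm.

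Informally, the label $q$ allows an average to be multiplied by a factor as large as $\Gamma_q$, provided the labels used in its pieces tend to increase from left to right. Raising $j$ by $1$ relaxes both this constraint and the length of the average, at the cost of a factor $2^{2^{-q}}$, and these costs have a finite product. The factor $\pi_q$ makes the averages with label $q$ depend on $A$ in the same way that $u_q$ does.

\begin{lemma}\label{lem:basic}
Let $A\subseteq\N$ be finite and $x\in c_{00}$.
\begin{enumerate}
\item $\|\cdot\|_A$ is a $1$-subsymmetric norm, and $\|x\|_{\ell^\infty}\leq\|x\|_A\leq\|x\|_{\ell^1}$.
\item If $D\subseteq A$, then $\|x\|_D\leq\|x\|_A$.
\item If $x$ has at most $N_{q-1}$ non-zero coordinates, then $\|x\|_A=\|x\|_{A\cap[1,q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each part is an induction on $A$. Part (a) is clear, as $\gamma_{q,j}\leq n_{q,j}$. For (b), a sequence admissible in $D$ is admissible in $A$, and the induction hypothesis for $A\cap[1,q)$ gives $\pi_q(D)\leq\pi_q(A)$ for $q\in D$.

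For (c), a term with label $r\geq q$ is at most $\|x\|_{\ell^1}/N_{r-1}\leq\|x\|_{\ell^\infty}$, by (a) and \eqref{eq:small}. A term with label $r<q$ is unchanged when $A$ and the $A_i$ are intersected with $[1,q)$, by the induction hypothesis for the $A_i$.
\end{proof}

For arbitrary $A\subseteq\N$, define $\|x\|_A$ to be the eventual value of $\|x\|_{A\cap[1,q)}$ as $q\to\infty$, and define $\pi_q(A)$ by \eqref{eq:pi} for every $q$. Then \eqref{eq:norm} and Lemma \ref{lem:basic} hold for all $A$, the maximum in \eqref{eq:norm} is attained, and $\pi_q(A)$ is monotone in $A$. We abbreviate
\[
\|x\|=\|x\|_{\N},\qquad \|x\|_{>M}=\|x\|_{(M,\infty)}.
\]
By Lemma \ref{lem:basic}(c) and the choice of $u_q$,
\begin{equation}\label{eq:pi2}
\pi_q(A)=\min\{1,\ 2\|u_q\|_A/\|u_q\|\}.
\end{equation}

\begin{defn}
$\X$ is the completion of $c_{00}$ with respect to $\|\cdot\|$.
\end{defn}

The unit vectors $(e_n)$ form a normalized $1$-subsymmetric basis of $\X$. The rest of this section consists of four estimates. The first allows unequal coefficients in \eqref{eq:norm}, as well as the value $j=J_q$.

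\begin{lemma}\label{lem:average}
Let $0\leq j\leq J_q$, let $(A_1,\ldots,A_d)$ be $(q,j)$-admissible in $A$, and let $z_1,\ldots,z_d$ be successive vectors. If $0\leq a_i\leq1/n_{q,j}$ and $\sum_i a_i\leq1$, then
\[
\pi_q(A)\gamma_{q,j}\sum_{i=1}^da_i\|z_i\|_{A_i}\leq\Big\|\sum_{i=1}^dz_i\Big\|_A.
\]
\end{lemma}

\begin{proof}
If $j=J_q$, then $\gamma_{q,j}=1$ and the left side is at most $\max_i\|z_i\|_{A_i}$, which suffices. Otherwise, $\sum_i a_i\|z_i\|_{A_i}$ is at most $1/n_{q,j}$ times the sum of the $\min\{d,n_{q,j}\}$ largest of the numbers $\|z_i\|_{A_i}$. The corresponding subsequence of $(A_i)$ is admissible, so \eqref{eq:norm} applies.
\end{proof}

The next two bound the effect of discarding small labels.

\begin{lemma}\label{lem:discard}
For all $A\subseteq\N$, $M\geq0$, and $x\in c_{00}$,
\[
\|x\|_A\leq\Big(\prod_{r\in A,\ r\leq M}\Gamma_r\Big)\|x\|_{A\cap(M,\infty)}.
\]
In particular, $\|x\|\leq G_{M+1}\|x\|_{>M}$, and $\pi_q(A)\geq1/G_q$ for all $q$.
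\end{lemma}

\begin{proof}
We may assume that $A$ is finite and use induction on $A$. Write $P(A)$ for the product and $A'=A\cap(M,\infty)$. The supremum norm satisfies the bound, so consider a term of $\|x\|_A$ with label $q$. If $q\leq M$, the term is at most
\[
\Gamma_q\max_i\|x\|_{A_i}\leq\Gamma_q\max_iP(A_i)\|x\|_{A'}\leq P(A)\|x\|_{A'},
\]
since $A_i\subseteq A\setminus\{q\}$. If $q>M$, then $(A_i)$ is admissible in $A'$. The induction hypothesis for $A\cap[1,q)$, applied to $u_q$, gives $\pi_q(A)\leq P(A)\pi_q(A')$, so the term is again at most $P(A)\|x\|_{A'}$.

The last assertion holds because $\|u_q\|_{[1,q)}\leq G_q\|u_q\|_\emptyset$.
\end{proof}

\begin{lemma}\label{lem:sharp}
For all $A\subseteq\N$, $q\in\N$, and $x\in c_{00}$, we have $\|x\|_A\leq\pi_q(A)\Gamma_q\|x\|_{>q}$.
\end{lemma}

\begin{proof}
Fix $q$ and use induction on finite $A$. Put $L=\pi_q(A)\Gamma_q$. By Lemma \ref{lem:discard}, $L\geq\Gamma_q/G_q\geq2G_q\geq1$. By the induction hypothesis and the monotonicity of $\pi_q$, we have $\|\cdot\|_D\leq L\|\cdot\|_{>q}$ for each proper subset $D$ of $A$. Consider a term of $\|x\|_A$ with label $r$.

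If $r>q$, then $(A_i)$ is admissible in $(q,\infty)$. Also $\|u_r\|_A=\|u_r\|_{A\cap[1,r)}\leq L\|u_r\|_{>q}$, whence $\pi_r(A)\leq L\pi_r((q,\infty))$ by \eqref{eq:pi2}. So the term is at most $L\|x\|_{>q}$.

If $r=q$, the term is at most $L\max_i\|x\|_{A_i}\leq L\|x\|_{>q}$.

If $r<q$, at most $4^{J_r}$ of the sets $A_i$ contain $q$, by Lemma \ref{lem:descent}(c). By \eqref{eq:small}, these contribute at most $\frac12L\|x\|_{>q}$ to the term. For each remaining $i$, Lemma \ref{lem:discard} gives $\|x\|_{A_i}\leq\big(\prod_{r<r'<q}\Gamma_{r'}\big)\|x\|_{>q}$. So these together contribute at most $G_q\|x\|_{>q}\leq\frac12L\|x\|_{>q}$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $F\subseteq\N$ have $N_q$ elements. Then $\|\one_F\|_{>q}=1$, and for all $A\subseteq\N$ and $x\in c_{00}$,
\[
\|\one_F\|_A\leq\pi_q(A)\Gamma_q\qquad\text{and}\qquad
\pi_q(A)\frac{\Gamma_q}{N_q}\sum_{n\in F}|e_n^*(x)|\leq\|Fx\|_{A\cup\{q\}}.
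\]
In particular, $\|\one_F\|=\Gamma_q$, and $(e_n)$ is not equivalent to the standard basis of $c_0$ or of any $\ell^p$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:basic}(c) gives $\|\one_F\|_{>q}=\|\one_F\|_\emptyset=1$, and the first inequality follows by Lemma \ref{lem:sharp}. The second is \eqref{eq:norm} with $j=0$, the $E_i$ singletons, and the $A_i$ empty. Since $\pi_q(\N)=1$, they give $\|\one_F\|=\Gamma_q$. Finally, $\Gamma_q\to\infty$, while $\log\Gamma_q/\log N_q\leq2^{-J_q}\to0$.
\end{proof}

\section{A comparison principle for block sequences}\label{sec:3}

The following theorem provides all of the operators that we will need.

\begin{thm}\label{thm:comparison}
Let $x_1,\ldots,x_m$ and $y_1,\ldots,y_m$ be two sequences of successive vectors in $c_{00}$, let $A\subseteq\N$, and let $B_1,\ldots,B_m$ be successive sets with $B_k\subseteq(k,\infty)$. Suppose that
\begin{equation}\label{eq:hyp}
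\|x_k\|_D\leq\|y_k\|_{D\cup B_k}\qquad\text{for all $k$ and all $D\subseteq A$}.
\end{equation}
Then
\[
\Big\|\sum_{k=1}^mx_k\Big\|_A\leq50\,\Big\|\sum_{k=1}^my_k\Big\|_{A\cup B_1\cup\cdots\cup B_m}.
\]
\end{thm}

For the proof, we unwind the recursion \eqref{eq:norm}.

\begin{defn}
Let $A$ be finite. An \emph{$A$-tree} is a finite rooted tree in which each node $t$ carries a set $A_t$ and a functional $f_t$, such that $A_t=A$ at the root and:
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $t$ is a leaf, then $f_t$ is one of the $e_n^*$.
\item Otherwise, there are $q=q_t\in A_t$ and $0\leq j=j_t<J_q$ such that the children of $t$ can be listed as $s_1,\ldots,s_d$, where $d\leq n_{q,j}$, the functionals $f_{s_1},\ldots,f_{s_d}$ are successive, $(A_{s_1},\ldots,A_{s_d})$ is $(q,j)$-admissible in $A_t$, and
\[
f_t=c_t\sum_{i=1}^df_{s_i},\qquad c_t=\pi_q(A_t)\frac{\gamma_{q,j}}{n_{q,j}}.
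\]
\end{enumerate}
We write $s\prec t$ if $s$ is a proper ancestor of $t$, and put $\lambda_t=\prod_{s\prec t}c_s$.
\end{defn}

By induction, $|f_t(w)|\leq\|w\|_{A_t}$ for all nodes $t$ and vectors $w$. Conversely, for each non-zero $x\geq0$ there is an $A$-tree whose root functional $f$ has $\supp(f)\subseteq\supp(x)$ and $f(x)=\|x\|_A$. The functionals at two incomparable nodes are successive, in one order or the other. By \eqref{eq:small}, $c_t\leq2^{-q_t}$.

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
We may assume that $A$ is finite, that each $x_k\geq0$, and that $x=\sum_kx_k\neq0$. Let $R$ be the norm of $\sum_ky_k$ appearing in the conclusion. By \eqref{eq:hyp}, $\|x_k\|_A\leq R$ for all $k$. Fix an $A$-tree whose root functional $f$ has $\supp(f)\subseteq\supp(x)$ and $f(x)=\|x\|_A$.

Say that a node $t$ \emph{meets} $k$ if $\supp(f_t)\cap\supp(x_k)\neq\emptyset$. Call $t$ \emph{pure} if it meets exactly one index, and \emph{mixed} otherwise. Leaves are pure, as are descendants of pure nodes. If the root is pure then $f(x)\leq R$, so assume that it is mixed. From now on we consider only those indices $k$ which the root meets.

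If three pairwise incomparable nodes meet $k$, then the support of the middle one lies between two points of $\supp(x_k)$, so that node is pure. Hence,
\begin{equation}\label{eq:two}
\text{an antichain contains at most two mixed nodes meeting $k$.}
\end{equation}

We first attach each $k$ to a single node. Let $S_k$ be the set of mixed nodes which have a pure child meeting $k$. Each leaf meeting $k$ has an ancestor in $S_k$, namely the last mixed node on its branch. So $f(x_k)$ is the sum of $\lambda_tf_t(x_k)$ over the $\prec$-minimal elements $t$ of $S_k$. By \eqref{eq:two} there are at most two of these, and we choose one, $t_k$, with
\begin{equation}\label{eq:attach}
f(x_k)\leq2\lambda_{t_k}f_{t_k}(x_k).
\end{equation}
Let $l_k\geq1$ be the number of pure children of $t_k$ meeting $k$. By \eqref{eq:two} again, at most $l_k+2\leq3l_k$ children of $t_k$ meet $k$.

Fix $k$, and write $t=t_k$, $q=q_t$, $j=j_t$. Call $k$ \emph{wide} if $l_k\geq n_{q,j+1}$, and \emph{narrow} otherwise. If $k$ is wide, apply Lemma \ref{lem:average}, with $j+1$ in place of $j$ and all coefficients equal to $1/(3l_k)$, to the restrictions of $x_k$ to $\supp(f_s)$, where $s$ ranges over the children of $t$ meeting $k$. Since $\gamma_{q,j}\leq2\gamma_{q,j+1}$, this gives
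\begin{equation}\label{eq:wide}
f_t(x_k)\leq\frac{6l_k}{n_{q,j}}\|x_k\|_{A_t}.
\end{equation}
If $k$ is narrow, choose a child $s_k$ of $t$ which maximizes $f_{s_k}(x_k)$. Then $s_k$ meets $k$ and
\begin{equation}\label{eq:narrow}
f_t(x_k)\leq3l_kc_t\|x_k\|_{A_{s_k}}.
\end{equation}
In this case $3l_kc_t\leq3\Gamma_q/(2n_{q,j+1})\leq2^{-q}$, by \eqref{eq:small}.

Next we discard the indices for which $B_k$ could conflict with the labels of the tree. Call $k$ \emph{negligible} if either $q_t>k$ for some $t\prec t_k$, or $k$ is narrow and $q_{t_k}>k$. In the first case $\lambda_{t_k}\leq2^{-k}$, and in the second $f_{t_k}(x_k)\leq2^{-k}R$. Therefore,
\begin{equation}\label{eq:negligible}
\sum_{k\text{ negligible}}\lambda_{t_k}f_{t_k}(x_k)\leq R.
\end{equation}

Let $H$ be the set of indices which are not negligible. For each mixed node $t$, put
\begin{gather*}
H_t=\{k\in H:t\preceq t_k\},\qquad z_t=\sum_{k\in H_t}y_k,\qquad \widetilde A_t=A_t\cup\bigcup_{k\in H_t}B_k,\\
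V_t=\sum_{k\in H_t}\frac{\lambda_{t_k}}{\lambda_t}f_{t_k}(x_k).
\end{gather*}
The node $t$ meets every element of $H_t$. Moreover, $H_t$ is an interval in $H$. Indeed, suppose that $k\in H$ lies strictly between two elements of $H_t$, and let $s$ be a pure child of $t_k$ meeting $k$. Then $\supp(f_s)$ lies between two points of $\supp(f_t)$, so $s$ and $t$ are comparable. As $s$ is pure and $t$ is mixed, $t\prec s$, and so $t\preceq t_k$.

Let $C_q=12\cdot2^{2^{1-q}}$, so that $12\leq C_q\leq24$ and $C_q=2^{2^{-q}}C_{q+1}$.

\begin{claim}
For every mixed node $t$, $V_t\leq C_{q_t}\|z_t\|_{\widetilde A_t}$.
\end{claim}

\begin{proof}[Proof of claim]
Assume inductively that this holds for the mixed children of $t$. Write $q=q_t$, $j=j_t$, $n=n_{q,j}$, $n'=n_{q,j+1}$, and $Z=\|z_t\|_{\widetilde A_t}$. Let $H'$ and $H''$ be the sets of wide and of narrow $k\in H$, respectively, with $t_k=t$. Then $V_t=V'+V''$, where
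\[
V'=\sum_{k\in H'}f_t(x_k),\qquad V''=\sum_{k\in H''}f_t(x_k)+c_t\sum_sV_s,
\]
and $s$ ranges over the mixed children of $t$ with $H_s\neq\emptyset$. Put $b=\sum_{k\in H'}l_k/n$, so that $0\leq b\leq1$. By \eqref{eq:wide} and \eqref{eq:hyp},
\[
V'\leq6bZ.
\]

To each summand of $V''$ we associate a set $I\subseteq H_t$, a child $s_I$ of $t$, and a mass $\mu_I$:
\begin{itemize}
\item for $k\in H''$, take $I=\{k\}$, $s_I=s_k$, and $\mu_I=l_k/n$;
\item for a mixed child $s$, take $I=H_s$, $s_I=s$, and $\mu_I=1/n$.
\end{itemize}
Let $y_I=\sum_{k\in I}y_k$ and $D_I=A_{s_I}\cup\bigcup_{k\in I}B_k$. Each mixed child $s$ has $q_s>q$. So \eqref{eq:narrow}, \eqref{eq:hyp}, and the induction hypothesis give
\begin{equation}\label{eq:rest}
V''\leq C_{q+1}\pi_q(A_t)\gamma_{q,j}\sum_I\mu_I\|y_I\|_{D_I}.
\end{equation}

The sets $I$ are disjoint intervals in $H$. We list them in increasing order, so that the vectors $y_I$ are successive, and check that $(D_I)$ is $(q,j+1)$-admissible in $\widetilde A_t$. If $k\in I$, then $q\leq k$ because $k$ is not negligible, and so $D_I\subseteq\widetilde A_t\cap(q,\infty)$. Since $s_I$ meets each element of $I$, the map $I\mapsto s_I$ is non-decreasing with respect to the order of the children of $t$.

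This map is also at most three-to-one. A pure child can be $s_I$ only once. If a mixed child $s$ equals $s_k$, then another child of $t$ also meets $k$, so $k$ is the least or the greatest index met by $s$; the only other possibility for $I$ is $H_s$. By Lemma \ref{lem:descent}(a), the sequence $(A_{s_I})$ has descent at most $3\cdot4^j$. The sets $\bigcup_{k\in I}B_k$ are successive. By Lemma \ref{lem:descent}(b), $(D_I)$ has descent at most $3\cdot4^j+1\leq4^{j+1}$, as required.

Each mass is at most $n'/n=1/(2n')$. The numbers $l_k$, for $k\in H'\cup H''$, count disjoint sets of pure children, and $t$ has at most $n$ children in all, so $\sum_I\mu_I\leq1-b$. Thus the coefficients $a_I=\mu_I/(1-b/2)$ are at most $1/n'$ and have sum at most $1$. We apply Lemma \ref{lem:average} to \eqref{eq:rest}, using $\pi_q(A_t)\leq\pi_q(\widetilde A_t)$ and $\gamma_{q,j}=2^{2^{-q}}\gamma_{q,j+1}$, and obtain
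\[
V''\leq C_q(1-b/2)Z.
\]
As $C_q\geq12$, it follows that $V_t\leq6bZ+C_q(1-b/2)Z\leq C_qZ$.
\end{proof}

At the root, the claim yields $\sum_{k\in H}\lambda_{t_k}f_{t_k}(x_k)\leq24R$. Together with \eqref{eq:attach} and \eqref{eq:negligible}, this gives $f(x)\leq2(24R+R)=50R$.
\end{proof}

\section{Subsequences and spreading models}\label{sec:4}

For a sequence $(x_k)$ of vectors of norm one in $c_{00}$, let
\[
\delta((x_k))=\lim_{M\to\infty}\limsup_{k\to\infty}\|x_k\|_{>M}.
\]
The limit exists, as $\|x\|_{>M}$ is non-increasing in $M$. The next proposition is the reason for both the constraint on descent and the factor $2$ in \eqref{eq:pi}.

\begin{prop}\label{prop:positive}
For every sequence $(x_k)$ of vectors of norm one in $c_{00}$, $\delta((x_k))>0$.
\end{prop}

\begin{proof}
Suppose that $\delta((x_k))=0$. Then $\|x_k\|_{\ell^\infty}\to0$, so after deleting finitely many $k$, each $\|x_k\|$ is equal to one of its terms. That is, there are $q_k$, $j_k<J_{q_k}$, $d_k\leq n_{q_k,j_k}$, successive sets $(E_{k,i})_{i\leq d_k}$, and a $(q_k,j_k)$-admissible sequence $(A_{k,i})_{i\leq d_k}$ with
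\begin{equation}\label{eq:attained}
1=\frac{\gamma_{q_k,j_k}}{n_{q_k,j_k}}\sum_{i=1}^{d_k}\|E_{k,i}x_k\|_{A_{k,i}}.
\end{equation}

\begin{claim}
$q_k\to\infty$.
\end{claim}

\begin{proof}[Proof of claim]
If not, pass to a subsequence on which $(q_k,j_k,d_k)$ has a constant value $(q,j,d)$ and, for each $i\leq d$, the sets $A_{k,i}$ converge pointwise to some $A_i\subseteq\N$. We still have $\delta((x_k))=0$. Any finitely many elements of the limit sets belong to the corresponding $A_{k,i}$ for large $k$, so $\des(A_1,\ldots,A_d)\leq4^j$. By Lemma \ref{lem:descent}(c), at most $4^j$ of the $A_i$ are infinite.

Suppose that $A_i$ is finite, and let $M$ be any upper bound for it. For large $k$ we have $A_{k,i}\cap[1,M]=A_i$, so by Lemma \ref{lem:discard},
\[
\limsup_k\|x_k\|_{A_{k,i}}\leq\Big(\prod_{r\in A_i}\Gamma_r\Big)\limsup_k\|x_k\|_{>M}.
\]
The product does not depend on $M$, so $\|x_k\|_{A_{k,i}}\to0$. Letting $k\to\infty$ in \eqref{eq:attained} gives $1\leq4^j\Gamma_q/n_{q,j}$, which contradicts \eqref{eq:small}.
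\end{proof}

Let $x_k'=u_{q_k}/\|u_{q_k}\|$. When $q_k>M$, the sequence $(A_{k,i})_i$ is admissible in $(M,\infty)$, so by \eqref{eq:attained} and \eqref{eq:pi2},
\[
\|x_k\|_{>M}\geq\pi_{q_k}((M,\infty))=\min\{1,\ 2\|x_k'\|_{>M}\}.
\]
Hence, for every $M$ such that $\limsup_k\|x_k\|_{>M}<1$,
\[
\limsup_k\|x_k'\|_{>M}\leq\tfrac12\limsup_k\|x_k\|_{>M}.
\]
In particular $\delta((x_k'))=0$, so the whole argument can be repeated with $(x_k')$ in place of $(x_k)$. Fixing one such $M$ and iterating, we find vectors $x$ of norm one with $\|x\|_{>M}$ arbitrarily small. But $\|x\|_{>M}\geq1/G_{M+1}$, by Lemma \ref{lem:discard}.
\end{proof}

\begin{lemma}\label{lem:copy}
Let $(w_k)$ be a normalized block sequence and $\varepsilon>0$. Suppose that there are successive finite sets $B_k\subseteq(k,\infty)$ with $\|w_k\|_{B_k}\geq\varepsilon$ for all $k$. Then there are operators $S,Q:\X\to\X$ such that $Se_k=w_k$ and $Qw_k=e_k$ for all $k$, $\|S\|\leq50$, and $\|Q\|\leq50/\varepsilon$.
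\end{lemma}

\begin{proof}
For all scalars $a_k$ and sets $D$, we have $\|a_kw_k\|_D\leq|a_k|=\|a_ke_k\|_D$. So Theorem \ref{thm:comparison}, with $A=\N$ and empty sets in place of the $B_k$, shows that $e_k\mapsto w_k$ extends to an operator $S$ of norm at most $50$.

Let $E_k=\supp(w_k)$. By the Hahn--Banach theorem, there are functionals $g_k$ with $g_k(w_k)=1$ and $|g_k(x)|\leq\varepsilon^{-1}\|E_kx\|_{B_k}$ for all $x\in c_{00}$. Then $\|g_k(x)e_k\|_D\leq\|\varepsilon^{-1}E_kx\|_{D\cup B_k}$ for all $D$. By Theorem \ref{thm:comparison}, $Qx=\sum_kg_k(x)e_k$ defines an operator of norm at most $50/\varepsilon$.
\end{proof}

In the situation of Lemma \ref{lem:copy}, $(w_k)$ is equivalent to $(e_n)$ and $SQ$ is a projection onto $[w_k]$.

\begin{proof}[Proof of Theorem \ref{thm:Rosenthal}]
Let $(x_k)$ be a normalized block sequence, and let $\varepsilon=\delta((x_k))/2$, which is positive by Proposition \ref{prop:positive}. For each $M$ there are infinitely many $k$ with $\|x_k\|_{>M}\geq\varepsilon$, and for each such $k$ there is a finite $B\subseteq(M,\infty)$ with $\|x_k\|_B\geq\varepsilon$. So we can recursively choose a subsequence $(w_k)$ and sets $B_k$ as in Lemma \ref{lem:copy}. This subsequence is equivalent to $(e_n)$ and has complemented span.

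If $\X$ contained $c_0$ or $\ell^p$, then by the usual gliding hump argument, some normalized block sequence would be equivalent to the standard basis of that space. By the previous paragraph, $(e_n)$ would be as well, contrary to Lemma \ref{lem:flat}. As $\X$ has an unconditional basis and contains neither $c_0$ nor $\ell^1$, it is reflexive by James' theorem (see \S3.3 in \cite{AK}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spreading}]
By reflexivity, a normalized basic sequence $(x_k)$ in $\X$ is weakly null. After passing to a subsequence, there is a normalized block sequence $(w_k)$ with $\sum_k\|x_k-w_k\|<\infty$. By Theorem \ref{thm:Rosenthal}, we may also assume that $(w_k)$ is equivalent to $(e_n)$ and has complemented span. The tails of $(w_k)$ then have these properties with uniform constants. By the principle of small perturbations (see \S1.3 in \cite{AK}), some tail of $(x_k)$ has them too.

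A spreading model generated by a sequence is generated by each of its subsequences. Since the norm of $\X$ is invariant under spreads, a spreading model of a sequence equivalent to $(e_n)$ is itself equivalent to $(e_n)$. Lemma \ref{lem:flat} completes the proof.
\end{proof}

\section{Isomorphisms between block subspaces}\label{sec:5}

To prove Theorem \ref{thm:homogeneous}, we show that $\X$ and any one of its block subspaces embed complementably into each other, and then use Pe{\l}czy\'nski's decomposition method \cite{P1}. We write $Y\approx Z$ if $Y$ and $Z$ are isomorphic with a constant bounded by an absolute constant, and give direct sums the maximum norm. Recall that if $S:Z\to Y$ and $Q:Y\to Z$ have norms bounded by absolute constants and $QS$ is the identity, then $Y\approx Z\oplus\ker Q$.

One of the two embeddings is supplied by Theorem \ref{thm:Rosenthal}, but without a bound. We obtain a bound by blocking.

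\begin{lemma}\label{lem:uniform}
For every normalized block sequence $(x_k)$ and every $M$, there is a non-zero finite sum $z$ of distinct terms of $(x_k)$ with $\|z\|\leq200\|z\|_{>M}$.
\end{lemma}

\begin{proof}
Let $\delta=\delta((x_k))>0$. Choose $q>M$ with $u_q=e_1$ and $\limsup_k\|x_k\|_{>q}<2\delta$. Note that $\pi_q$ is identically $1$. Recursively choose $k_1<\cdots<k_{N_q}$ and successive finite sets $A_i\subseteq(q,\infty)$ such that
\[
\|x_{k_i}\|_{A_i}\geq\delta/2\qquad\text{and}\qquad\|x_{k_i}\|_{>q}\leq2\delta,
\]
and let $z=\sum_ix_{k_i}$. The sequence $(A_i)$ is $(q,0)$-admissible in $(M,\infty)$, so $\|z\|_{>M}\geq\Gamma_q\delta/2$.

Now apply Theorem \ref{thm:comparison} with $A=(q,\infty)$, $y_i=2\delta e_i$, and $B_i=\emptyset$. By Lemma \ref{lem:flat}, it gives
\[
\|z\|_{>q}\leq100\delta\,\|e_1+\cdots+e_{N_q}\|_{>q}=100\delta.
\]
So $\|z\|\leq100\Gamma_q\delta$, by Lemma \ref{lem:sharp}.
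\end{proof}

\begin{prop}\label{prop:minimal}
For every block subspace $Y$ of $\X$, there is a Banach space $Z$ with $Y\approx\X\oplus Z$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:uniform} repeatedly to tails of the normalized block sequence spanning $Y$. This produces a normalized block sequence $(w_k)$ in $Y$ which satisfies the hypothesis of Lemma \ref{lem:copy} with $\varepsilon=1/200$. The operator $S$ of that lemma maps into $Y$, and we restrict $Q$ to $Y$.
\end{proof}

For the opposite embedding, each block vector is imitated by a vector with constant coefficients.

\begin{prop}\label{prop:universal}
For every block subspace $Y$ of $\X$, there is a Banach space $Z$ with $\X\approx Y\oplus Z$.
\end{prop}

\begin{proof}
Let $Y=[y_k]$. Replacing each $y_k$ by a rational vector lying between $|y_k|$ and $2|y_k|$ changes $Y$ by a $2$-isomorphism. So, after normalizing, we may assume that $y_k=u_{q_k}/\|u_{q_k}\|$, where $(q_k)$ is strictly increasing and $q_k>k$. By \eqref{eq:pi2},
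\[
\|y_k\|_D\leq\pi_{q_k}(D)\leq2\|y_k\|_D\qquad\text{for all }D\subseteq\N.
\]
Take successive sets $F_k$ with $N_{q_k}$ elements, and let
\[
w_k=\frac1{\Gamma_{q_k}}\one_{F_k},\qquad g_k=\frac{\Gamma_{q_k}}{N_{q_k}}\sum_{n\in F_k}e_n^*.
\]
These form a biorthogonal system. By Lemma \ref{lem:flat}, for all $D\subseteq\N$ and $x\in c_{00}$,
\begin{gather*}
\|w_k\|_D\leq\pi_{q_k}(D)\leq2\|y_k\|_D,\\
\|g_k(x)y_k\|_D\leq\pi_{q_k}(D)|g_k(x)|\leq\|F_kx\|_{D\cup\{q_k\}}.
\end{gather*}
We apply Theorem \ref{thm:comparison} twice, first with $B_k=\emptyset$ and then with $B_k=\{q_k\}$. It shows that $Sy_k=w_k$ defines an operator $S:Y\to\X$ of norm at most $100$, and that $Qx=\sum_kg_k(x)y_k$ defines an operator $Q:\X\to Y$ of norm at most $50$. Clearly $QS$ is the identity on $Y$.
\end{proof}

The decomposition method usually relies on an infinite $\ell^p$-sum. We use instead a universal block subspace, together with the Schr\"oder--Bernstein argument for unconditional bases (cf.~\cite{W}). Fix a block sequence $(v_q)$ in which each $v_q$ is a spread of $u_q$, and let $U=[v_q]$.

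\begin{lemma}\label{lem:absorb}
For every block subspace $Y$ of $\X$, $U\approx U\oplus Y$.
\end{lemma}

\begin{proof}
As above, we may assume that $Y$ is spanned by a block sequence $(u_{q_k})$ with $(q_k)$ strictly increasing. Let $P=\{q_k:k\in\N\}$. By invariance under spreads, $Y$ is isometric to $[v_q]_{q\in P}$.

The vectors $u_{q_k}$ are distinct, so each vector in the list $(u_q)$ still appears at infinitely many indices outside of $P$. Hence there is a strictly increasing $\sigma:\N\to\N\setminus P$ with $u_{\sigma(q)}=u_q$ for all $q$, and $v_q\mapsto v_{\sigma(q)}$ extends to an isometry. Let $O=\bigcup_{m\geq0}\sigma^m(P)$, so that $\sigma(O)=O\setminus P$. The map $\tau$ which equals $\sigma$ on $O$ and the identity elsewhere is a bijection from $\N$ onto $\N\setminus P$. By unconditionality, $v_q\mapsto v_{\tau(q)}$ and its inverse both have norm at most $2$. Thus,
\[
U\approx[v_q]_{q\notin P}\oplus[v_q]_{q\in P}\approx U\oplus Y.\qedhere
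\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
By Proposition \ref{prop:universal}, $\X\approx U\oplus Z$ for some $Z$. Lemma \ref{lem:absorb}, applied to $U$ and to $\X$, gives
\[
\X\approx U\oplus U\oplus Z\approx U\oplus\X\approx U.
\]
So, by the same lemma, $\X\approx\X\oplus Y$ for every block subspace $Y$, including $Y=\X$. By Proposition \ref{prop:minimal}, $Y\approx\X\oplus Z'$ for some $Z'$. Therefore,
\[
Y\approx\X\oplus\X\oplus Z'\approx\X\oplus Y\approx\X.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:continuum}]
For $1\leq s<\infty$, let $\|x\|_{A,s}=\big\||x|^s\big\|_A^{1/s}$. These are the $s$-convexifications of our norms (see \S1.d in \cite{LT2}), and they are again $1$-subsymmetric norms. Let $\X_s$ be the completion of $c_{00}$ under $\|\cdot\|_{\N,s}$.

The map $x\mapsto|x|^s$ preserves supports and sums of successive vectors. So Theorem \ref{thm:comparison}, Proposition \ref{prop:positive}, and Lemma \ref{lem:uniform} hold, as stated, for the new norms. Lemma \ref{lem:flat} holds with $\pi_q(A)$ and $\Gamma_q$ replaced by their $s$th roots; for its second inequality, use that an average is at most the corresponding $s$th power mean. Likewise, \eqref{eq:pi2} shows that $\pi_q(A)^{1/s}$ lies between $\|u_q^{1/s}\|_{A,s}/\|u_q^{1/s}\|_{\N,s}$ and twice this ratio. The other arguments in \S\ref{sec:4} and \S\ref{sec:5} use only these facts. With $u_q^{1/s}$ in place of $u_q$, they prove Theorem \ref{thm:Rosenthal}, Corollary \ref{cor:spreading}, and Theorem \ref{thm:homogeneous} for $\X_s$.

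Suppose that $\X_s$ and $\X_{s'}$ have isomorphic infinite-dimensional subspaces. By Corollary \ref{cor:spreading}, a normalized basic sequence in one of these has a subsequence which is equivalent to the bases of both spaces. Comparing the norms of $e_1+\cdots+e_{N_q}$, the ratios $\Gamma_q^{1/s}/\Gamma_q^{1/s'}$ are bounded above and away from zero, and so $s=s'$.
\end{proof}

\section{Further questions}\label{sec:last}

By Lemma \ref{lem:flat}, none of our examples has finite cotype. The proof of Theorem \ref{thm:comparison} depends on the fact that the pieces in \eqref{eq:norm} are successive, and does not apply directly to norms with lower estimates for disjoint vectors.

\begin{ques}
Is there a uniformly convex space with a basis, not isomorphic to any $\ell^p$, which is isomorphic to all of its block subspaces, or whose basis is a Rosenthal basis?
\end{ques}

For the same reason, we have no control over permutations of the basis.

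\begin{ques}
Can an example have a symmetric basis? If a space with an unconditional basis is isomorphic to every subspace spanned by an infinite sequence of disjointly supported non-zero vectors, must it be $c_0$ or some $\ell^p$?
\end{ques}

Finally, Corollary \ref{cor:spreading} shows that every infinite-dimensional subspace of $\X$ contains a complemented copy of $\X$. The proof of Theorem \ref{thm:homogeneous} would therefore extend to any infinite-dimensional complemented subspace $Y$ for which $\X\oplus Y$ is isomorphic to $\X$.

\begin{ques}
Is $\X$ prime?
\end{ques}

\end{document}
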